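\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\F{{\mathbb F}}\def\A{{\mathbb A}}\def\E{{\mathbb E}}
\def\FF{{\mathfrak F}}\def\GL{{\rm GL}}\def\Vol{{\rm Vol}}
\def\mx{{\rm max}}\def\row{{\rm row}}\def\col{{\rm col}}\def\wt{{\rm wt}}
\def\cC{{\mathcal C}}\def\cI{{\mathcal I}}\def\cJ{{\mathcal J}}\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}\def\cX{{\mathcal X}}\def\cY{{\mathcal Y}}
\def\fm{{\mathfrak m}}\def\fz{{\mathfrak z}}\def\fg{{\mathfrak g}}\def\sU{{\mathsf U}}
\def\half{{\tfrac12}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\numberwithin{equation}{section}

\title{Non-vanishing at the central point in $S_n$-families of Artin $L$-functions}
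\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the central values of the Artin $L$-functions $\zeta_K(s)/\zeta(s)$ as $K$ ranges over monogenized number fields of degree $n$. Assuming GRH, we prove for every $n$ that a positive proportion of these values are non-zero. Under the same hypothesis we find the asymptotics of their mean and the order of magnitude of all their positive moments.
\end{abstract}

\section{Introduction}

Let $K$ be an $S_n$-field, that is, a number field of degree $n$ whose normal closure has Galois group $S_n$. The Artin $L$-function $L(s,\rho_K)=\zeta_K(s)/\zeta(s)$ has root number $+1$, and it is expected never to vanish at $s=\frac12$. Shankar, S\"odergren and Templier~\cite{SST} gave evidence for this by showing that several geometric families of $S_n$-fields have symplectic symmetry type in the sense of Katz and Sarnak. They point out that their one-level density has too small a support to yield a positive proportion of non-vanishing, and they record this as an open problem for $n\ge3$. In this paper we obtain a positive proportion, under the generalized Riemann hypothesis, for their family of monogenized fields in every degree.

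Fix $n\ge2$ and let $V$ be the space of polynomials $f(t)=t^n+a_1t^{n-1}+\cdots+a_n$. Put $R_f=\Z[t]/(f)$ and $K_f=\Q[t]/(f)$. We denote by $V(\Z)^\mx$ the set of irreducible $f$ for which $R_f$ is the ring of integers of $K_f$. The family $\FF$ is the set of orbits of $V(\Z)^\mx$ under the translations $f(t)\mapsto f(t+m)$, $m\in\Z$. Each orbit has one representative with $0\le a_1<n$, and $\FF(x)$ consists of the orbits whose representative has height $\max_i|a_i|^{n(n-1)/i}<x$. The fields in $\FF(x)$ have discriminant $O(x)$. By \cite{BSW} and \cite[\S5.2]{SST},
\begin{equation}\label{count}
|\FF(x)|\sim\frac{2^{n-1}n}{\zeta(2)}\,x^{\frac12+\frac1n},
\end{equation}
and $100\%$ of the members of $\FF$ are $S_n$-fields.

By GRH we shall mean the Riemann hypothesis for $\zeta(s)$ and for the Dedekind zeta functions of number fields of degree $n$. It implies $L(\frac12,\rho_K)\ge0$. We do not assume Artin's holomorphy conjecture.

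\begin{theorem}\label{th:main}
Let $n\ge2$ and assume GRH. There is a constant $c>0$ such that, for all large $x$, at least $c|\FF(x)|$ members $K$ of $\FF(x)$ are $S_n$-fields with $\zeta_K(\frac12)\ne0$. The same holds, with another constant, if we also prescribe the signature of $K$ and its splitting types at finitely many primes, provided that each of these occurs in $\FF$.
\end{theorem}

Evertse and Gy\H{o}ry~\cite{EG} proved that the number of times a field occurs in $\FF$ is bounded in terms of $n$. Thus we also have the following.

\begin{corollary}
Under GRH, there are $\gg X^{\frac12+\frac1n}$ non-isomorphic $S_n$-fields $K$ with absolute discriminant at most $X$ and $\zeta_K(\frac12)\ne0$.
\end{corollary}

Our second theorem confirms the growth of the moments that Keating and Snaith~\cite{KS} predict for a symplectic family. Let $V(\Z_p)^\mx$ be the set of $f\in V(\Z_p)$ for which $\Z_p[t]/(f)$ is a maximal order. For such $f$, let $L_p(s,f)$ be the zeta function of this order multiplied by $1-p^{-s}$.

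\begin{theorem}\label{th:moments}
Let $n\ge2$ and assume GRH. As $x\to\infty$,
\begin{equation}\label{mean}
\frac1{|\FF(x)|}\sum_{K\in\FF(x)}L(\half,\rho_K)\sim\frac{\log x}2\prod_p\frac p{p+1}\int_{V(\Z_p)^\mx}L_p(\half,f)\,df,
\end{equation}
and for every real $k>0$,
\begin{equation}\label{allmoments}
\frac1{|\FF(x)|}\sum_{K\in\FF(x)}L(\half,\rho_K)^k\asymp_k(\log x)^{k(k+1)/2}.
\end{equation}
\end{theorem}

For quadratic fields, the mean value is due to Jutila~\cite{Jutila}. A positive proportion of non-vanishing was obtained by \"Ozl\"uk and Snyder~\cite{OS} under GRH and by Soundararajan~\cite{Sound1} unconditionally. For cubic fields ordered by discriminant, Shankar, S\"odergren and Templier~\cite{SST2} proved unconditionally that infinitely many have $\zeta_K(\frac12)<0$. Recently Ahlquist~\cite{Ahl} proved under GRH that at least $75\%$ of them have $\zeta_K(\frac12)\neq0$, by extending the support of the one-level density to $(-1,1)$. The usual deduction from the one-level density needs support beyond $2/5$, while the support known from \cite{SST} for $\FF$ is of order $n^{-3}$. We have found no positive proportion result in the literature for any $n\ge4$.

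We do not use the one-level density. The proof proceeds in three steps. First, in Section~\ref{s:orders}, we evaluate unconditionally the twisted first moment of the zeta functions of all the orders $R_f$, maximal or not. The approximate functional equation has length $x^{1/2}$, which is nearly the size of the family, and we avoid it. Instead we parametrize the ideals of the rings $R_f$ by pairs consisting of a matrix and a vector, and apply Poisson summation to the matrix. Only nilpotent matrices survive. We do not compute their contribution. Their behavior under scaling at the prime $2$ shows that the first moment satisfies a linear recurrence in the height, with characteristic roots indexed by the partitions of $n$. We prove this for large $\Re s$, where everything converges absolutely, and carry it to $s=\frac12$ with the three circles theorem. Two of the roots give the main term and the others give a power saving.

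Second, in Section~\ref{s:sieve}, we sieve to maximal orders. The tail estimate of Bhargava, Shankar and Wang~\cite{BSW} does not suffice here, because the central value attached to an order can exceed that of its field by a power of the index. We control this with a bound for the number of irreducible polynomials in an ideal of $\Z[t]$. It is an arithmetic analogue of Max Noether's theorem on linear systems on plane curves (see \cite{Hartshorne}).

Third, in Section~\ref{s:mollify}, we compare a mollified first moment with upper bounds for mollified higher moments. Here we follow Soundararajan~\cite{Sound2}, Harper~\cite{Harper} and Radziwi\l\l--Soundararajan~\cite{RS}, in the form developed by Lester--Radziwi\l\l~\cite{LR}. David, Florea and Lal\'in~\cite{DFL} used this strategy to prove non-vanishing for cubic characters. The theorems are deduced in Section~\ref{s:proofs}.

The integral used in the first step is the elliptic part of the Jacquet--Zagier trace formula~\cite{JZ,Yang}, in the Lie algebra version studied by Cheng~\cite{Cheng}. Its local factors are those of Yun~\cite{Yun}. Related averages over cubic polynomials appear in the work of Matz~\cite{Matz} and Deng--Espinosa~\cite{DE}. The shape of our characteristic roots was suggested by the count of twisted Higgs bundles by Mozgovoy and Schiffmann~\cite{MS}.

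We emphasize that GRH is essential in our third step, and that the proportion we obtain is small and depends on $n$. It would be interesting to remove the hypothesis, and to treat quartic and quintic fields ordered by discriminant.

\section{General setup for zeta functions of monogenic orders}\label{s:setup}

Throughout, $N=n(n-1)/2$, $\nu=n(n+1)/2$ and $H(f)=\max_i|a_i|^{1/i}$. For a scalar $c$, the polynomial $c\cdot f$ has coefficients $c^ia_i$, and we write $f/T$ for $T^{-1}\cdot f$. The discriminant satisfies $\Delta(c\cdot f)=c^{2N}\Delta(f)$. We use Lebesgue measure on $V(\R)$ and the Haar probability measure on $V(\Z_p)$. Implied constants may depend on $n$ and $\epsilon$. The letter $C$ denotes a constant that may change from line to line.

\subsection{Zeta functions of orders}

For $f\in V(\Z_p)$, let $r_f(p^j)$ be the number of ideals of index $p^j$ in $\Z_p[t]$ that contain $f$, and put $\zeta_{f,p}(s)=\sum_jr_f(p^j)p^{-js}$. For irreducible $f\in V(\Z)$, let $q(f)$ be the index of $R_f$ in the maximal order, and put
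\[
\zeta_f(s)=\prod_p\zeta_{f,p}(s)=\sum_{k\ge1}r_f(k)k^{-s}.
\]
The $\Z$-dual of $R_f$ is isomorphic to $R_f$ as a module. Hence \cite[Theorems 1.2 and 2.5]{Yun} give
\begin{equation}\label{yun}
\zeta_f(s)=P_f(s)\zeta_{K_f}(s),\qquad P_f(s)=\prod_{p^\delta\|q(f)}P_{f,p}(p^{-s}),
\end{equation}
where $P_{f,p}$ is a polynomial of degree $2\delta$ with $P_{f,p}(z)=(pz^2)^\delta P_{f,p}(1/pz)$, and
\begin{equation}\label{fe}
\zeta_f(s)=\cX_f(s)\zeta_f(1-s),\qquad \cX_f(s):=|\Delta(f)|^{\frac12-s}\,\frac{\Gamma_f(1-s)}{\Gamma_f(s)}.
\end{equation}
Here $\Gamma_f$ is the usual gamma factor. It depends only on the signature, so $\cX_f$ is defined for all $f\in V(\R)$ with $\Delta(f)\ne0$.

\subsection{Local counting}

The following count is classical in substance; compare \cite[\S4]{Yun}.

\begin{lemma}\label{l:ideals}
The number of ideals of index $p^j$ in $\Z_p[t]$ that contain a monic polynomial of degree $n$ is the coefficient of $z^j$ in $\prod_{d=1}^n(1-p^dz^d)^{-1}$. Consequently $\Z[t]$ has $O(k^{1+\epsilon})$ such ideals of index $k$, and for $\Re s>0$,
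\begin{equation}\label{localmean}
\int_{V(\Z_p)}\zeta_{f,p}(s)\,df=\prod_{d=1}^n(1-p^{-ds})^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_d$ be the generating series for degree $d$, so that $Z_0=1$. Let $g$ be a monic polynomial of least degree $d$ in an ideal $I$ of finite index. By Nakayama's lemma, $g$ generates the image of $I$ in $\F_p[t]$. Thus $I=(g)+pI'$ with $I'=(I:p)\ni g$, and $I$ has index $p^d$ times that of $I'$.

Conversely, an ideal $I'$ and a monic $g\in I'$ of degree $d$ give such an $I$. Two choices of $g$ give the same $I$ exactly when they are congruent modulo $pI'$, so each $I'$ gives $p^d$ ideals. Hence $Z_d-Z_{d-1}=p^dz^dZ_d$. For \eqref{localmean}, note that each ideal counted in the lemma meets $V(\Z_p)$ in a set of measure $p^{-j}$.
\end{proof}

In particular $\zeta_f(s)\ll1$ for $\Re s\ge3$. By \eqref{fe} and the Phragm\'en--Lindel\"of principle, on any fixed compact set
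\begin{equation}\label{convex}
(s-1)\zeta_f(s)\ll(1+H(f))^C.
\end{equation}

\begin{lemma}\label{l:small}
We have $r_f(p)\le n$, $r_f(p^2)\ll p$ and $r_f(p^3)\ll p^2$. Moreover $r_f(p^3)\ll p$ unless $f\in(p,t-c)^3$ for some $c\in\Z$.
\end{lemma}

\begin{proof}
At most $n$ maximal ideals $\fm$ contain $(p,f)$, and it suffices to count $\fm$-primary ideals. If the residue field is larger than $\F_p$, only $\fm$ itself can have index at most $p^3$. So let $\fm=(p,t-c)$ and localize at $\fm$. The ideals of index $p^2$ are the $p+1$ ideals $J=(y,z^2)$ with $\fm=(y,z)$. Each ideal of index $p^3$ is the preimage of a line in the plane $J/\fm J$ for some such $J$. Given $J\ni f$, only one of the $p+1$ lines contains $f$, unless $f\in\fm J=(y^2,yz,z^3)$. In that case $y$ divides the class of $f$ in $\fm^2/\fm^3$. If $f\notin\fm^3$, this happens for at most two $J$.
\end{proof}

Maximality at $p$ depends only on $f$ modulo $p^2$, and it fails on a set of measure $p^{-2}$ \cite[Proposition 3.5]{ABZ}. Using Lemma~\ref{l:small} for the terms $j\le2$ and \eqref{localmean} for the others, we obtain
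\begin{equation}\label{nonmax}
\int_{V(\Z_p)\setminus V(\Z_p)^\mx}\zeta_{f,p}(\sigma)\,df\ll p^{-6/5}\qquad(\sigma\ge\tfrac25).
\end{equation}

\subsection{Weights and the expected main term}

A \emph{weight of modulus $Q$} is a product $\phi=\prod_p\phi_p$ of functions $\phi_p:V(\Z_p)\to\C$ such that $|\phi_p|\le1$, $\phi_p$ is defined modulo $Q$, $\phi_p=1$ for $p\nmid Q$, and $\phi_p(c\cdot f)=\phi_p(f)$ for all $c\in\Z_p^\times$. Conditions on the factorization type modulo $p$, or on maximality at $p$, have this invariance. We call $\phi$ \emph{inert} if, for some odd prime $p_0$, the function $\phi_{p_0}$ is supported on polynomials that are irreducible modulo $p_0$. Define
\[
A_\phi(s)=\prod_p\int_{V(\Z_p)}\phi_p(f)\zeta_{f,p}(s)\,df,\qquad
A^\mx_\phi(s)=\prod_p\int_{V(\Z_p)^\mx}\phi_p(f)\zeta_{f,p}(s)\,df.
\]
Let $\cC$ be the circle $|s-\frac12|=1/(10N)$. By \eqref{localmean} and \eqref{nonmax}, both functions equal $\zeta(s)\zeta(2s)\cdots\zeta(ns)$ times an Euler product that converges absolutely for $\Re s\ge\frac25$; for $A_\phi$ it is a finite product. So they are $O(Q^\epsilon)$ on $\cC$, and inside $\cC$ they have at most a simple pole at $\frac12$.

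Fix a smooth function $\Psi$ on $V(\R)$ with compact support in $\{\Delta\ne0\}$. For $A(s)=\alpha/(s-\frac12)+\beta+\cdots$, put
\begin{align}
\cM_T(A)&=\lim_{s\to\frac12}\int_{V(\R)}\Psi(f)\bigl(A(s)+\cX_{T\cdot f}(s)A(1-s)\bigr)df\notag\\
&=(2N\alpha\log T+2\beta)\int\Psi+O_\Psi(|\alpha|).\label{MT}
\end{align}
This is linear in $A$, and $\cM_T(A)\ll\log T\cdot\max_\cC|A|$ for $T\ge2$.

\section{The first moment over all monogenic orders}\label{s:orders}

The results of this section are unconditional.

\begin{theorem}\label{th:orders}
There is a constant $C=C(n)$ such that, for all inert weights $\phi$ of modulus $Q$ and all $T\ge2$,
\[
\sum_{f\in V(\Z)}\phi(f)\Psi(f/T)\zeta_f(\half)=T^\nu\cM_T(A_\phi)+O_\Psi(Q^CT^{\nu-1/5}).
\]
\end{theorem}

Our estimates will be uniform when $\Psi$ varies in a bounded set of test functions. After rescaling $\Psi$ we may therefore assume that $T=2^j$. We put
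\[
S_j(s)=S_j(s;\Psi)=2^{-j\nu}\sum_{f\in V(\Z)}\phi(f)\Psi(f/2^j)\zeta_f(s).
\]
For a partition $\lambda$ of $n$, let $\row(\lambda)$ and $\col(\lambda)$ be the numbers of unordered pairs of boxes of its diagram that lie in a common row and in a common column. Define
\[
e_\lambda(s)=(1-s)\,\row(\lambda)+s\,(\col(\lambda)-N).
\]
Then $e_{(1^n)}(s)=0$ and $e_{(n)}(s)=N(1-2s)$. If $\lambda'$ is the transpose of $\lambda$, then
\begin{equation}\label{transpose}
e_\lambda(s)=N(1-2s)+e_{\lambda'}(1-s).
\end{equation}
Every $\lambda\ne(n),(1^n)$ has two boxes that share neither a row nor a column. Hence $e_\lambda(\frac12)\le-\frac12$, and so
\begin{equation}\label{roots}
\Re e_\lambda(s)\le-\tfrac3{10}\qquad(s\in\cC,\ \lambda\ne(n),(1^n)).
\end{equation}

\subsection{Distributions on the enhanced nilpotent cone}

The group $G=\GL_n$ acts on pairs consisting of an $n\times n$ matrix and a column vector by $g(X,v)=(gXg^{-1},gv)$. Let $\cN$ be the set of nilpotent matrices over $\Q_2$. For a function $\varphi$ of such pairs, put $\tau\varphi(Y,v)=\varphi(Y/2,v)$. The classification of orbits in the next proof is known, see \cite{AH} and, for the version with Frobenius coordinates, \cite{BB}. We include the argument since we need the stabilizers.

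\begin{lemma}\label{l:cone}
Let $\Re s$ be irrational. Let $\mu$ be a linear form on $C_c^\infty(\cN\times\Q_2^n)$ such that $\mu(\varphi(g\,\cdot))=|\det g|_2^{-s}\mu(\varphi)$ for all $g\in G(\Q_2)$. Then
\[
\mu\circ\prod_\lambda\bigl(\tau-2^{e_\lambda(s)+N(s-1)}\bigr)=0,
\]
where $\lambda$ runs over the partitions of $n$.
\end{lemma}

\begin{proof}
Let $w=(Y,v)$. Write $\Q_2^n$ as a sum of Jordan blocks with generators $b_i$ and dimensions $n_i$. Multiplying each $b_i$ by a unit of $\Q_2[Y]$, we may assume $v=\sum_iY^{l_i}b_i$ with $0\le l_i\le n_i$. So there are finitely many orbits, and each is stable under scaling of $Y$. They can be ordered so that each is open in the union of itself and the later ones, and these unions are closed. Removing one orbit at a time, we see that it suffices to prove the following about equivariant distributions on a single orbit: either they vanish, or the orbit is attached to a partition $\lambda$ which determines it, and $\tau$ acts on them by $2^{e_\lambda(s)+N(s-1)}$.

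On an orbit $G/G_w$, such distributions form a space of dimension at most one. It is non-zero only if $|\det|^s$ agrees on $G_w$ with the modulus character of $G_w$ (suitably normalized), see \cite[\S1]{BZ}. That character takes values in $2^\Z$. Suppose that $v$ lies in a proper $Y$-stable direct summand with a $Y$-stable complement. The map that is $1$ on the summand and $2$ on the complement lies in $G_w$. Since $\Re s$ is irrational, the orbit then carries no distribution.

In the remaining case $m_i:=n_i-1-l_i\ge0$ for all $i$. If $i\ne j$, $l_i\le l_j$ and $m_i\ge m_j$, then replacing $b_i$ by $b_i+Y^{l_j-l_i}b_j$ removes the $j$-th component of $v$, which we have excluded. So we may order the blocks with $l_1>l_2>\cdots$ and $m_1>m_2>\cdots$. Let $\lambda$ be the partition whose $i$-th diagonal hook has arm $m_i$ and leg $l_i$. With $\omega=\sum_i(i-1)n_i$, we have
\begin{equation}\label{rowcol}
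\row(\lambda)=\omega+\sum_i\binom{m_i+1}2,\qquad\col(\lambda)=\omega+\sum_i\binom{l_i+1}2.
\end{equation}

Grade $\Q_2^n$ by giving $Y^kb_i$ the degree $k-l_i$. Then $Y$ has degree $1$ and $v$ has degree $0$. For a graded space, let $\wt$ be the sum of the degrees in a homogeneous basis. By \eqref{rowcol}, $\wt(\Q_2^n)=\row(\lambda)-\col(\lambda)$.

The centralizer $\fz$ of $Y$ in $\fg=M_n(\Q_2)$ has a basis consisting of the maps $b_i\mapsto Y^kb_j$ with $\max(0,n_j-n_i)\le k<n_j$. Such a map has degree $k-l_j+l_i$. This is positive, except for the projections onto the blocks, which have degree $0$. The map $Z\mapsto Zv$ on $\fz$ is injective in degree $0$, and its image is the part of $\Q_2^n$ of non-negative degree. Its kernel $\fg_w$ is therefore positively graded. Thus $G_w=1+\fg_w$ is unipotent, and
\[
\wt(\fg_w)=\wt(\fz)-\sum_i\binom{m_i+1}2.
\]
Next, ${\rm ad}\,Y$ raises degrees by one and maps $\fg/\fz$ isomorphically onto $\fz^\perp$, the orthogonal complement for the trace form. Since $\wt(\fg)=0$, this gives $-\wt(\fz)+n^2-\dim\fz=\wt(\fz)$. As $\dim\fz=\sum_i(2i-1)n_i=n+2\omega$, we find $\wt(\fz)=N-\omega$. Hence $\wt(\fg_w)=N-\row(\lambda)$.

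The distribution on this orbit is $\varphi\mapsto\int_{G/G_w}\varphi(gw)|\det g|^s\,dg$. Let $\gamma$ act by $2^{-d}$ in degree $d$. Then $\gamma$ normalizes $G_w$ and $\gamma w=(Y/2,v)$. Substituting $g\mapsto g\gamma^{-1}$, we see that $\tau$ acts by
\[
|\det\gamma|_2^{-s}\,\bigl|\det({\rm Ad}\,\gamma\mid\fg_w)\bigr|_2^{-1}=2^{-s(\row(\lambda)-\col(\lambda))-N+\row(\lambda)}=2^{e_\lambda(s)+N(s-1)},
\]
as required.
\end{proof}

\subsection{A recurrence in the height}

Let $\sU$ denote the shift $j\mapsto j+1$ on sequences, and put $s_0=n+2$.

\begin{proposition}\label{p:rec}
For every $B>0$, uniformly for $2^j\ge Q^4$ and $|s-s_0|\le s_0+1$,
\begin{equation}\label{rec}
(s-1)\prod_\lambda\bigl(\sU-2^{e_\lambda(s)}\bigr)S_j(s)\ll_{B,\Psi}2^{-jB}.
\end{equation}
\end{proposition}

\begin{proof}
The left-hand side is entire. By \eqref{convex} it is $O(2^{Cj})$ for $|s-s_0|\le2s_0+2$. By the three circles theorem it suffices to prove \eqref{rec} for $|s-s_0|\le1$, and by continuity we may assume that $\Re s$ is irrational.

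\smallskip\noindent\emph{The global integral.}
Let $w_f=(C_f,e_1)$, where $C_f$ is the companion matrix of $f$ and $e_1$ is the first basis vector. Let $f_X$ be the characteristic polynomial of $X$. If $v$ is a cyclic vector for $X$, then $(X,v)=gw_f$ for a unique $g$ and $f$. Namely, $f=f_X$, and $g$ has columns $v,Xv,\dots,X^{n-1}v$.

Let $F_p(X,v)$ be $\phi_p(f_X)$ on $M_n(\Z_p)\times\Z_p^n$ and zero elsewhere. For Schwartz--Bruhat functions $\Phi_\infty$ and $\Phi_2$ at the places $\infty$ and $2$, put $\Phi=\Phi_\infty\otimes\Phi_2\otimes\bigotimes_{p>2}F_p$ and
\[
\cJ(\Phi_\infty,\Phi_2)=\sum_{f\in V(\Q)}\int_{G(\A)}\Phi(gw_f)|\det g|^s\,dg,
\]
where each $G(\Z_p)$ has volume one. This converges absolutely, because $\Re s\ge n+1$. Indeed, the finite components confine $f$ to a lattice and $g$ to a compact set of matrices over the finite adeles, and the integral of $|\det g|^{\Re s}$ over the integral matrices is $\prod_{d<n}\zeta(\Re s-d)$. At infinity, $|\det g|^{\Re s}dg$ has polynomially bounded density with respect to Lebesgue measure. Both $g$ and $H(f)$ are polynomially bounded in terms of $gw_f$. So the real integral is bounded by $(1+H(f))^{-\nu-1}$ times a Schwartz seminorm of $\Phi_\infty$.

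Because $\phi$ is inert, only matrices with irreducible characteristic polynomial contribute, and for these every $v\ne0$ is cyclic. Therefore
\begin{equation}\label{unfold}
\cJ(\Phi_\infty,\Phi_2)=\int_{G(\A)/G(\Q)}\ \sum_{v\in\Q^n\setminus0}\ \sum_{X\in M_n(\Q)}\Phi(g(X,v))\,|\det g|^s\,dg.
\end{equation}

We now express $S_j(s)$ through $\cJ$. Identify $\Q_p^n$ with $K_f\otimes\Q_p$ so that $w_f$ becomes $(t,1)$. Then $gw_f$ is integral exactly when the lattice $g^{-1}\Z_p^n$ is stable under $t$ and contains $1$. In this case $f\in V(\Z_p)$, and the lattice contains $R_f\otimes\Z_p$ with index $|\det g|_p^{-1}$. Duality matches these lattices with the ideals of the same index. So the local integral of $F_p$ is $\phi_p(f)\zeta_{f,p}(s)$.

At infinity, fix $\eta\in C_c^\infty(G(\R))$ of integral one. Define $F_\infty(gw_f)=\Psi(f)\eta(g)|\det g|^{-s}$, and let $F_\infty$ vanish on pairs that are not cyclic. This is a smooth function of compact support. Write $\Phi^{[i]}(X,v)=\Phi(2^{-i}X,v)$. We have $(2^{-i}C_f,e_1)=d\,w_{f/2^i}$ for a diagonal matrix $d$ of determinant $2^{-iN}$. Thus the local integral of $F_\infty^{[i]}$ is $2^{iNs}\Psi(f/2^i)$, and
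\begin{equation}\label{SJ}
\cJ(F_\infty^{[i]},F_2)=2^{i(\nu+Ns)}S_i(s).
\end{equation}

\smallskip\noindent\emph{Poisson summation.}
A hat will denote the Fourier transform in the matrix variable, taken with respect to the trace form and the standard additive character. Put $R=2^{j/2-1}$. Multiplying $\widehat F_\infty$ by a smooth cutoff at scale $R$, we write $F_\infty=F'+F''$, where $\widehat{F'}$ is supported on matrices of operator norm at most $R$ and every seminorm of $F''$ is $O_B(R^{-B})$. By the bounds above, $F''$ contributes $O_B(2^{Ci}R^{-B})$ to \eqref{SJ}. This is negligible for $j\le i\le j+O(1)$. It remains to show that the contribution $S'_i$ of $F'$ to $S_i(s)$ satisfies the recurrence exactly at $i=j$.

Define a linear form $\mu$ by $\mu(\widehat\Phi_2)=\cJ(F',\Phi_2)$. It has the equivariance required in Lemma~\ref{l:cone}. Substitute $X\mapsto2^iX$ in \eqref{unfold}. This leaves $F_p$ unchanged for odd $p$, since $\phi_p$ is invariant under $\Z_p^\times$. Hence
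\[
\cJ(F'^{[i]},F_2)=\cJ(F',F_2^{[-i]})=2^{in^2}\mu(\tau^i\widehat F_2).
\]
Since $n^2=\nu+N$, we get
\begin{equation}\label{Smu}
S'_i=2^{iN(1-s)}\mu(\tau^i\widehat F_2).
\end{equation}

Let $U\subset M_n(\Q_2)$ be the open and closed set of matrices whose eigenvalues all have absolute value less than $(QR)^{-1}$. Suppose that $\widehat\Phi_2$ is supported on $U\times\Q_2^n$. Apply Poisson summation to the innermost sum in \eqref{unfold}, with $\Phi_\infty=F'$. It becomes $\sum_Y\widehat\Phi(g(Y,v))$. Each $\widehat F_p$ is supported on $Q^{-1}M_n(\Z_p)\times\Z_p^n$. So an eigenvalue of a contributing $Y\in M_n(\Q)$ has absolute value at most $R$ above $\infty$, at most $|Q|_p^{-1}$ above an odd prime $p$, and less than $(QR)^{-1}$ above $2$. By the product formula it is zero. Thus only nilpotent $Y$ contribute, and $\mu(\widehat\Phi_2)=0$ whenever $\widehat\Phi_2$ vanishes on $\cN\times\Q_2^n$.

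It follows that the restriction of $\mu$ to $C_c^\infty(U\times\Q_2^n)$ factors through the quotient $C_c^\infty(\cN\times\Q_2^n)$. For $i\ge j$ we have $2^i>Q^2R$, so $\tau^i\widehat F_2$ is supported on $U\times\Q_2^n$. Lemma~\ref{l:cone} and \eqref{Smu} now give $\prod_\lambda(\sU-2^{e_\lambda(s)})S'_i=0$ at $i=j$.
\end{proof}

\subsection{Proof of Theorem \ref{th:orders}}

Put $\xi=2^{N(1-2s)}$ and $b_s(\sU)=\prod_{\lambda\ne(n),(1^n)}(\sU-2^{e_\lambda(s)})$. By Proposition~\ref{p:rec}, the functions $(s-1)(\sU-\xi)b_s(\sU)S_j(s)$ converge as $j\to\infty$, with error $O_B(2^{-jB})$, to a function holomorphic in $|s-s_0|<s_0+1$.

We identify the limit near $s_0$. There we may write $S_j(s)$ as a sum over the ideals $I$ of $\Z[t]$, of $[\Z[t]:I]^{-s}$ times a normalized count of the polynomials in $I$. By Lemma~\ref{l:ideals} and dominated convergence, $S_j(s)\to A_\phi(s)\int\Psi$. By analytic continuation, for $s\in\cC$ and $2^j\ge Q^4$,
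\begin{equation}\label{first}
(\sU-\xi)\,b_s(\sU)\Bigl(S_j(s)-A_\phi(s)\int\Psi\Bigr)\ll_B2^{-jB}.
\end{equation}
Let $\Psi_s(f)=\Psi(f)\cX_f(s)$. By \eqref{fe}, $S_j(s;\Psi)=\xi^jS_j(1-s;\Psi_s)$. Applying \eqref{first} to $1-s$ and $\Psi_s$, and using \eqref{transpose}, we obtain
\begin{equation}\label{second}
(\sU-1)\,b_s(\sU)\Bigl(S_j(s)-\xi^jA_\phi(1-s)\int\Psi_s\Bigr)\ll_B2^{-jB}.
\end{equation}
Now put
\[
D_j(s)=S_j(s)-A_\phi(s)\int\Psi-\xi^jA_\phi(1-s)\int\Psi_s.
\]
Both \eqref{first} and \eqref{second} remain true with $D_j$ in place of the expression in parentheses. Subtracting them, and noting that $|1-\xi|\gg1$ on $\cC$, we find $b_s(\sU)D_j(s)\ll_B2^{-jB}$.

For $2^j\ll Q^4$ we have $D_j(s)\ll Q^C$ by \eqref{convex}. We solve the recurrence from these initial values, one linear factor at a time. By \eqref{roots} this gives $D_j(s)\ll Q^C2^{-j/5}$ on $\cC$ for all $j$, with a larger $C$. Finally $D_j$ is holomorphic inside $\cC$, because the two poles at $\frac12$ cancel. The theorem follows from the maximum principle. $\Box$

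\section{Sieving to maximal orders}\label{s:sieve}

\subsection{Irreducible polynomials in an ideal}

\begin{lemma}\label{l:noether}
Let $T\ge2$ and let $I\subset\Z[t]$ be an ideal of index $T^e$. The number of irreducible $f\in V(\Z)\cap I$ with $H(f)\le T$ is $O(1+T^{\nu-e+e^2/(2n^2)})$.
\end{lemma}

\begin{proof}
Fix one such $f$. The elements of $I$ of degree less than $n$ form a lattice $\Lambda$ of index $T^e$ in $\Z^n$. Use the norm $\|\sum g_it^i\|=\max_i|g_i|T^i$, and let $\mu_1\le\dots\le\mu_n$ be the successive minima of $\Lambda$. Every polynomial that we count differs from $f$ by a vector of $\Lambda$ of norm at most $2T^n$. So their number is $\ll\prod_i\max(1,T^n/\mu_i)$.

Integral vectors of norm less than $T^{i-1}$ have degree less than $i-1$, whence $\mu_i\ge T^{i-1}$. Multiplication by $t$ modulo $f$ preserves $\Lambda$ and has operator norm at most $2T$. It preserves no proper non-zero rational subspace, as $f$ is irreducible. Hence $\mu_{i+1}\le2T\mu_i$. Writing $\mu_i=2^{i-n}T^{i-1+e_i}$, we get $e_1\ge\dots\ge e_n\ge0$. By Minkowski's second theorem, $\sum e_i=e+O(1/\log T)$. If $e_1>n$ the count is $O(1)$. Otherwise it is
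\[
\ll T^{\nu-\sum_i\min(n+1-i,\,e_i)}.
\]

Let $\cY\subset[0,1]^2$ be the union of the rectangles $[\frac{i-1}n,\frac in]\times[0,\frac{e_i}n]$. It is stable under decreasing either coordinate. Let $\alpha=n^{-2}\sum e_i$ be its area, and $\alpha_-$ the area of its part below the line $x+y=1$. The sum in the last exponent is at least $n^2\alpha_-$. It thus suffices to show that $\alpha_-\ge\alpha-\alpha^2/2$.

Let $W=\{x:(x,1-x)\in\cY\}$, and let $w$ be its measure. If $(x,y)\in\cY$ lies above the line, then $x$ and $1-y$ both belong to $W$. So $\alpha_-\ge\alpha-w^2/2$. If $(x,y)\notin\cY$ lies below the line, then neither belongs to $W$. So $\alpha_-\ge\frac12-\frac12(1-w)^2=w-w^2/2$. We use the first bound if $w\le\alpha$ and the second if $w\ge\alpha$.
\end{proof}

\subsection{A weighted tail estimate}

Let ${\rm rad}\,q$ denote the product of the primes dividing $q$. Theorem 1.5 of \cite{BSW} treats separately the two ways in which $p^2$ can divide $\Delta(f)$. In each case it bounds by $O(T^{\nu+\epsilon}/M+T^{\nu-1/5+\epsilon})$ the number of $f$ with $H(f)<T$ for which this occurs at all primes dividing some squarefree $m>M$. Taking $M=Z^{1/2}$, we get for $1\le Z\le T^{2/5}$,
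\begin{equation}\label{bsw}
\#\{f\text{ irreducible}:\ H(f)\le T,\ {\rm rad}\,q(f)>Z\}\ll T^{\nu+\epsilon}Z^{-1/2}.
\end{equation}

\begin{proposition}\label{p:tail}
The sum of $|P_f(\frac12)|$ over the set in \eqref{bsw} is $O(T^{\nu+\epsilon}Z^{-1/(16n)})$.
\end{proposition}

\begin{proof}
Let $p^\delta\|q(f)$. By the functional equation of $P_{f,p}$, its terms of degrees $j$ and $2\delta-j$ agree at $z=p^{-1/2}$. Also $P_{f,p}(p^{-s})$ is $\zeta_{f,p}(s)$ times at most $n$ factors of the form $1-p^{-ds}$. Therefore
\[
|P_{f,p}(p^{-1/2})|\le2^{n+1}\sum_{j\le\delta}r_f(p^j)p^{-j/2}.
\]
We multiply over $p$ and use Lemma~\ref{l:small} for the terms with $j\le3$. This yields
\begin{equation}\label{km}
|P_f(\half)|\ll T^\epsilon\sum_{(k,m)}r_f(k)\,k^{-1/2}m^{1/2}.
\end{equation}
Here $k$ and $m$ are coprime with $km^3\mid q(f)$, every prime factor of $k$ occurs to at least the fourth power, $m$ is squarefree, and for each $p\mid m$ there is $0\le c_p<p$ with $f\in(p,t-c_p)^3$. In particular $km^3\ll T^N$.

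Since $r_f(k)\ll k^{1+\epsilon}$, the terms with $km^3\le Z^{1/4}$ contribute $O(T^\epsilon Z^{1/4})$ to \eqref{km}. By \eqref{bsw} their total is acceptable.

We sum the other terms over all irreducible $f$ with $H(f)\le T$, in dyadic ranges $k\asymp T^a$ and $m\asymp T^b$. We may assume $a+3b\le N$. A term counts ideals $I\ni f$ of index $k$, and for each of these $f$ lies in
\[
I\cap\bigcap_{p\mid m}\bigl(p^2,\ p(t-c_p),\ (t-c_p)^3\bigr).
\]
This ideal has index $km^4\asymp T^e$ with $e=a+4b$. There are $O(T^{a/4})$ choices for $k$, then $O(T^{a+\epsilon})$ for $I$, and $O(T^{2b})$ for $m$ and the $c_p$. By Lemma~\ref{l:noether}, the range contributes
\[
\ll T^{\frac34a+\frac52b+\epsilon}\bigl(1+T^{\nu-e+e^2/(2n^2)}\bigr).
\]
For the first term, $\frac34a+\frac52b\le\frac56(a+3b)\le\nu-\frac16(a+3b)$. For the second, $e^2\le(a+3b)(a+6b)\le N(a+6b)$, and so
\[
\tfrac34a+\tfrac52b-e+\frac{e^2}{2n^2}\le-\frac{a+6b}4+\frac{n-1}{4n}(a+6b)=-\frac{a+6b}{4n}.
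\]
Both terms are therefore $O(T^{\nu+\epsilon-(a+3b)/(4n)})$. As $T^{a+3b}\gg Z^{1/4}$, the proposition follows.
\end{proof}

\subsection{The first moment over fields}

From now on we assume GRH. In this subsection we use only its consequence $\zeta_K(\frac12)\ll|\Delta(K)|^\epsilon$, which follows for example from Lemma~\ref{l:sound} below. We abbreviate $L_f=L(\frac12,\rho_{K_f})$.

\begin{theorem}\label{th:fields}
There are $C,\delta>0$, depending only on $n$, such that for all inert weights $\phi$ of modulus $Q$ and all $T\ge2$,
\[
\sum_{f\in V(\Z)^\mx}\phi(f)\Psi(f/T)L_f=\frac{T^\nu\cM_T(A^\mx_\phi)}{\zeta(\frac12)}+O_\Psi(Q^CT^{\nu-\delta}).
\]
\end{theorem}

\begin{proof}
For squarefree $d$, let $\phi^{(d)}$ be $\phi$ times the indicator function of non-maximality at all primes dividing $d$. It is an inert weight of modulus $Qd^2$. The left-hand side times $\zeta(\frac12)$ equals
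\[
\sum_d\mu(d)\sum_{f\in V(\Z)}\phi^{(d)}(f)\Psi(f/T)\zeta_f(\half),
\]
where $\mu$ is now the M\"obius function. By \eqref{yun} and Proposition~\ref{p:tail}, the terms with $d>Z$ contribute $O(T^{\nu+\epsilon}Z^{-1/(16n)})$. To the others we apply Theorem~\ref{th:orders}, with total error $O(Q^CZ^{2C+1}T^{\nu-1/5})$.

By \eqref{nonmax}, $A_{\phi^{(d)}}\ll(Qd)^\epsilon d^{-6/5}$ on $\cC$, and $\sum_d\mu(d)A_{\phi^{(d)}}=A_\phi^\mx$. Completing the sum of the main terms thus costs $O(Q^\epsilon T^{\nu+\epsilon}Z^{-1/5})$. We take $Z=T^{1/(20C+10)}$.
\end{proof}

\section{Mollified moments}\label{s:mollify}

\subsection{The mollifier}

Write $-\frac{L'}L(s,\rho_K)=\sum_m\theta_K(m)\Lambda(m)m^{-s}$, so that $|\theta_K(p^k)|\le n-1$. For any $f\in V(\Z_p)$, let $\theta_f(p^k)+1$ be the number of distinct roots of $f$ in $\F_{p^k}$. Then $\theta_f=\theta_{K_f}$ for $f\in V(\Z)^\mx$. Let $\E$ denote the average over $\prod_pV(\Z_p)$. Since $f$ is divisible modulo $p$ by a given monic polynomial of degree $d\le2$ with probability $p^{-d}$, we have
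\begin{equation}\label{theta}
\E\,\theta_f(p)=0,\qquad\E\,\theta_f(p)^2=\E\,\theta_f(p^2)=1-1/p.
\end{equation}

Fix real numbers $u$ and $a,b\ge0$. Choose $z$ large in terms of these, then $\vartheta>0$ small, and let $T\to\infty$. For $0\le j\le J$ put
\[
\vartheta_j=e^{j-J}\vartheta,\qquad y_j=T^{\vartheta_j},\qquad\ell_j=2\lceil\vartheta_j^{-3/4}\rceil,
\]
where $J$ is the largest integer for which $y_0\ge z$. Thus $y_0<z^e$. For $j\geq1$ let $\cI_j$ be the set of primes in $(y_{j-1},y_j]$, so that $\sum_{p\in\cI_j}1/p\ll1$. With $E_\ell(x)=\sum_{k\le\ell}x^k/k!$, we define
\[
\cP_j(f)=\sum_{p\in\cI_j}\frac{\theta_f(p)}{\sqrt p},\qquad M(f)=\prod_{j=1}^JE_{\ell_j}(u\cP_j(f)).
\]
For even $\ell$, the polynomial $E_\ell$ is positive on $\R$ \cite[Lemma 1]{RS}. Comparing power series gives
\begin{equation}\label{trunc}
|E_\ell(x)|\le e^{|x|},\qquad|e^x-E_\ell(x)|\le e^{-\ell}e^{e|x|}.
\end{equation}
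In particular $E_\ell(x)=e^x(1+\varepsilon)$ with $|\varepsilon|\le e^{-\ell/2}$ when $|x|\le\ell/8$.

A \emph{block sum} is a sum $\cP=\sum_{p\in\cI_j}(\alpha_p\theta_f(p)p^{-1/2}+\beta_p\theta_f(p^2)p^{-1})$ with bounded real coefficients. Its terms are independent, of size $O(p^{-1/2})$ and of mean $O(1/p)$. Hoeffding's lemma gives $\E e^{x\cP}\le e^{C(1+x^2)}$ for all real $x$, and Jensen's inequality gives $\E e^\cP\gg1$. Together with \eqref{trunc}, this shows that for $m\ge1$ and fixed $r$,
\begin{equation}\label{block}
\E\,\cP^{2m}\le(Cm)^m,\quad\E\,E_{\ell_j}(\cP)^r\ll1,\quad\E\,E_{\ell_j}(\cP)=(1+O(e^{-\ell_j}))\,\E\,e^\cP.
\end{equation}

We say that a function of $f$ has \emph{length} at most $Y$ if it is a linear combination of at most $Y$ weights of modulus at most $Y$, with coefficients bounded by $1$. These bounds multiply under products. As $z$ is large, a block sum over $\cI_j$ has length at most $y_j$, and $E_{\ell_j}(\cP)$ has length at most $y_j^{2\ell_j}$. Since $\sum_j\ell_j\vartheta_j\ll\vartheta^{1/4}$, the mollifier $M$ has length $T^{O(\vartheta^{1/4})}$.

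\subsection{Upper bounds}

The next lemma is Soundararajan's inequality~\cite{Sound2}. We give the proof because $L(s,\rho_K)$ is allowed to have poles on the critical line. Put $w_y(m)=m^{-1/\log y}\log(y/m)/\log y$ for $m\le y$, and $w_y(m)=0$ for $m>y$.

\begin{lemma}\label{l:sound}
For every number field $K$ of degree $n$ and every $y\ge2$,
\[
\log L(\half,\rho_K)\le\sum_{p\le y}\Bigl(\frac{\theta_K(p)w_y(p)}{\sqrt p}+\frac{\theta_K(p^2)w_y(p^2)}{2p}\Bigr)+\frac{\log|\Delta(K)|}{\log y}+O(1).
\]
\end{lemma}

\begin{proof}
Write $L(s)=L(s,\rho_K)$, $D=|\Delta(K)|$ and $\sigma_0=\frac12+1/\log y$. For $\frac12<\sigma\le2$, the Hadamard product gives
\begin{equation}\label{hadamard}
\frac{L'}L(\sigma)=F(\sigma)-\half\log D+O(1),\qquad F(\sigma)=\sum_\rho\frac{\sigma-\frac12}{|\sigma-\rho|^2}\ge0,
\end{equation}
where $\rho$ runs over the non-trivial zeros of $\zeta_K$. Hence
\[
\log L(\half)\le\log L(\sigma_0)+\frac{\log D}{2\log y}+O(1).
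\]
Next, shift the contour of $\frac1{2\pi i}\int_{(2)}-\frac{L'}L(\sigma+w)\,y^ww^{-2}dw$ to the left. Dividing the result by $\log y$ and integrating over $\sigma\ge\sigma_0$, we obtain
\[
\log L(\sigma_0)=\sum_{m\ge2}\frac{\theta_K(m)\Lambda(m)w_y(m)}{\sqrt m\log m}-\frac1{\log y}\frac{L'}L(\sigma_0)+\sum_\rho\frac{{\rm ord}_\rho L}{\log y}\int_{\sigma_0}^\infty\frac{y^{\rho-\sigma}d\sigma}{(\rho-\sigma)^2},
\]
where $\rho$ now runs over all zeros and poles of $L$. The zeros of $\zeta$ and the trivial zeros contribute $O(1)$. The non-trivial zeros of $\zeta_K$ contribute at most $F(\sigma_0)/(e\log y)$. By \eqref{hadamard}, the last two terms together are at most $\log D/(2\log y)+O(1)$. The powers $p^k$ with $k\ge3$ contribute $O(1)$.
\end{proof}

\begin{proposition}\label{p:upper}
Let $\Omega\subset V(\R)$ be a product of bounded intervals of positive length. For large $T$,
\[
\sum_{\substack{f\in V(\Z)^\mx\\ f/T\in\Omega}}L_f^a\,M(f)^b\ll\Vol(\Omega)\,T^\nu(\log T)^\kappa,\qquad\kappa=\frac{a+(a+bu)^2}2,
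\]
where the implied constant does not depend on $\Omega$.
\end{proposition}

\begin{proof}
For $j\le i$, let $\cP_{j,i}$ be the part over $\cI_j$ of the prime sum in Lemma~\ref{l:sound} with $y=y_i$, written in terms of $\theta_f$. For large $T$ and every $0\le i\le J$, the lemma gives
\begin{equation}\label{logL}
\log L_f\le\sum_{1\le j\le i}\cP_{j,i}(f)+\frac{3N}{\vartheta_i}+O_z(1).
\end{equation}
Let $\mathcal S_j=\{\cP_j\}\cup\{\cP_{j,i}:j\le i\le J\}$ and $c^{-1}=8(1+a+(1+b)|u|)$. Call $j$ \emph{good} for $f$ if $|\cP(f)|\le c\ell_j$ for all $\cP\in\mathcal S_j$. Put $m_j=\lceil1/(10\vartheta_j)\rceil$ and
\[
W_J=1,\qquad W_i=\sum_{\cP\in\mathcal S_{i+1}}\Bigl(\frac\cP{c\ell_{i+1}}\Bigr)^{2m_{i+1}}\quad(i<J).
\]
Define the non-negative functions
\[
G_i=W_i\prod_{j\le i}E_{\ell_j}(a\cP_{j,i}+bu\cP_j)\prod_{j>i}\bigl(1+E_{\ell_j}(u\cP_j)^{\lceil b\rceil}\bigr).
\]
Given $f$, let $i\in[0,J]$ be maximal such that $1,\dots,i$ are all good. Then $W_i(f)\ge1$. By \eqref{trunc} and \eqref{logL}, $L_f^aM(f)^b\ll e^{3Na/\vartheta_i}G_i(f)$. It therefore suffices to bound the mean of $\sum_ie^{3Na/\vartheta_i}G_i$ over all $f\in V(\Z)$ with $f/T\in\Omega$.

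The mean of a weight of modulus $d\le T$ over this box differs from its expectation by $O_\Omega(d/T)$. Each $G_i$ has length at most $(J+1)T^{1/5+O(\vartheta^{1/4})}\le T^{1/4}$, so its mean is $\E G_i+O_\Omega(T^{-1/2})$. Since $e^{3Na/\vartheta_i}\le T^{3Na/\log z}\le T^{1/4}$, these errors are negligible.

The blocks are independent under $\E$. By \eqref{block} and \eqref{theta}, those with $j\le i$ contribute to $\E G_i$ a factor
\[
\ll\prod_{y_0<p\le y_i}\Bigl(1+\frac{(aw_{y_i}(p)+bu)^2+aw_{y_i}(p^2)}{2p}+O(p^{-3/2})\Bigr)\ll(\log T)^\kappa,
\]
because $w_y(p)$ and $w_y(p^2)$ are both $1+O(\log p/\log y)$. This settles the term $i=J$.

Let $i<J$. By \eqref{block} and the Cauchy--Schwarz inequality, the block $i+1$ contributes $\ll(J-i+1)(Cm_{i+1}/\ell_{i+1}^2)^{m_{i+1}}$, and each later block contributes $O(1)$. We have $m_{i+1}\asymp1/\vartheta_i$, $m_{i+1}/\ell_{i+1}^2\ll\vartheta_i^{1/2}$ and $J-i\le1/\vartheta_i$. Hence, for some $c'>0$,
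\[
e^{3Na/\vartheta_i}\,\E G_i\ll(\log T)^\kappa\exp\Bigl(\frac{C-c'\log(1/\vartheta_i)}{\vartheta_i}\Bigr).
\]
The numbers $1/\vartheta_i$ form a geometric progression, so the sum over $i$ is $O((\log T)^\kappa)$.
\end{proof}

\subsection{The mollified first moment}

Let $\phi$ be the indicator function of a choice of factorization types at finitely many primes, each of which occurs in $\FF$. We require that $f$ be irreducible modulo one odd prime, so that $\phi$ is inert. We take $z$ larger than all these primes.

\begin{proposition}\label{p:lower}
Let $\Psi\ge0$ be non-zero. If $\vartheta$ is small enough, then for large $T$,
\[
\sum_{f\in V(\Z)^\mx}\phi(f)\Psi(f/T)L_f\,M(f)\gg T^\nu(\log T)^{(1+(1+u)^2)/2}.
\]
\end{proposition}

\begin{proof}
Expand $M$ into weights and apply Theorem~\ref{th:fields} to each. For small $\vartheta$ the total error is $O(T^{\nu-\delta/2})$. Let $g_p(s,f)=(1-p^{-2s})L_p(s,f)$ on $V(\Z_p)^\mx$, and $g_p(s,f)=0$ elsewhere. By linearity the main term is $T^\nu\cM_T(A)/\zeta(\frac12)$, where $A(s)=\zeta(s)\zeta(2s)B(s)$ and
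\[
B(s)=\prod_{p\le y_0}\E(\phi_pg_p)\cdot\prod_{j=1}^J\E\Bigl(E_{\ell_j}(u\cP_j)\prod_{p\in\cI_j}g_p\Bigr)\cdot\prod_{p>y_J}\E g_p.
\]
We estimate $B$ on the disc $|s-\frac12|\le1/\log y_J$, with constants independent of $\vartheta$. By \eqref{localmean} and \eqref{nonmax}, $\E g_p=1+O(p^{-6/5})$. So the last product is $1+o(1)$. The first has a bounded number of factors. It is bounded on the disc, and bounded below by a positive constant at $s=\frac12$.

For $p\le y_J$ and maximal $f$ we have $g_p=1+\theta_f(p)p^{-s}+O(1/p)$. Using \eqref{theta}, we find $\E|g_p|^2\le1+O(1/p)$ and
\[
\E\bigl(g_p\,e^{u\theta_f(p)/\sqrt p}\bigr)=1+\frac{u+u^2/2}p+O\Bigl(p^{-6/5}+\frac{\log p}{p\log y_J}\Bigr).
\]
As $z$ is large, the product of these factors over $\cI_j$ has absolute value $\asymp1$, and it is positive at $s=\frac12$. By \eqref{trunc} and the Cauchy--Schwarz inequality, it differs from the $j$-th factor of $B$ by $O(e^{-\ell_j})$. For small $\vartheta$ we conclude that
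\[
B(s)\ll(\log y_J)^{u+u^2/2}\quad\text{on the disc},\qquad B(\half)\gg(\log y_J)^{u+u^2/2}.
\]
Cauchy's estimate then gives $B'(\frac12)\ll B(\frac12)\,\vartheta\log T$. In the notation of \eqref{MT}, $\alpha=\frac12\zeta(\frac12)B(\frac12)$ and $\beta\ll|\alpha|\vartheta\log T$. Thus
\[
\frac{\cM_T(A)}{\zeta(\frac12)}=(N+O(\vartheta))\,B(\half)\log T\int\Psi,
\]
and the proposition follows once $\vartheta$ is small.
\end{proof}

\section{Non-vanishing and moments in the family $\FF$}\label{s:proofs}

We first pass from polynomials to orbits. Let $x=T^{2N}$. For $f\in V(\R)$, let $f^0$ be the real translate of $f$ with $a_1=0$, and put
\[
\Omega_0=\{f\in V(\R):\ 0\le a_1<n,\ H(f^0)<1\}.
\]
This set is bounded and Jordan measurable, of volume $2^{n-1}n$. It contains open sets of every signature. An orbit with $H(f^0)<T$ has $T+O(1)$ representatives in $T\cdot\Omega_0$. The representative with $0\le a_1<n$ satisfies $H(f)=H(f^0)+O(1)$. Therefore the sum over $\FF(x)$ of a non-negative function lies between two quantities of the form
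\begin{equation}\label{orbits}
\frac{1+o(1)}T\sum_{f\in V(\Z)^\mx\cap\,T'\cdot\Omega_0},\qquad T'=T+O(1).
\end{equation}
Below, $\sum^*$ denotes a sum over $f\in V(\Z)^\mx$ weighted by $\phi(f)\Psi(f/T)$. Here $\phi$ is as in Proposition~\ref{p:lower}, and $0\le\Psi\le1$ is non-zero and supported in $\Omega_0$.

\subsection{Proof of Theorem \ref{th:main}}

Let $\phi$ impose the given splitting types, together with inertness at a further odd prime. Let $\Psi$ be supported on polynomials of the given signature. Take $u=-1$. Proposition~\ref{p:lower}, and Proposition~\ref{p:upper} with $a=b=2$, give
\[
{\sum}^*L_fM(f)\gg T^\nu(\log T)^{1/2},\qquad{\sum}^*L_f^2M(f)^2\ll T^\nu\log T.
\]
By the Cauchy--Schwarz inequality, $L_f\ne0$ for $\gg T^\nu$ of the polynomials in the sum. By \eqref{orbits} they represent $\gg T^{\nu-1}\asymp|\FF(x)|$ members of $\FF(x)$. Only $o(|\FF(x)|)$ of these fail to be $S_n$-fields. $\Box$

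\subsection{Proof of Theorem \ref{th:moments}}

The upper bound in \eqref{allmoments} is Proposition~\ref{p:upper} with $a=k$ and $b=0$. For the lower bound take $u=k-1$, so that $\sum^*L_fM(f)\gg T^\nu(\log T)^{(1+k^2)/2}$. If $k\le1$, we use
\[
\Bigl({\sum}^*L_fM(f)\Bigr)^2\le{\sum}^*L_f^k\cdot{\sum}^*L_f^{2-k}M(f)^2,
\]
where the last sum is $O(T^\nu(\log T)^{(2-k+k^2)/2})$ by Proposition~\ref{p:upper}. If $k>1$, we use
\[
\Bigl({\sum}^*L_fM(f)\Bigr)^k\le{\sum}^*L_f^k\cdot\Bigl({\sum}^*M(f)^{k/(k-1)}\Bigr)^{k-1},
\]
where the last sum is $O(T^\nu(\log T)^{k^2/2})$. In both cases $\sum^*L_f^k\gg T^\nu(\log T)^{k(k+1)/2}$. This proves \eqref{allmoments}.

To prove \eqref{mean} we must remove the inert prime. Sort the polynomials by the least odd prime $p\le(\log\log T)^2$ modulo which they are irreducible. This writes the constant function $1$ as $\phi_*$ plus a sum of inert weights, where $\phi_*$ detects that there is no such prime. All these weights have modulus $T^{o(1)}$.

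A proportion at least $1/(2n)$ of the elements of $V(\F_p)$ are irreducible. So $\E\phi_*\ll_B(\log T)^{-B}$ for every $B$. The same bound holds for $A^\mx_{\phi_*}$ on $\cC$, since by \eqref{localmean} each of these primes contributes a factor of absolute value at most $1-1/(2n)+O(p^{-2/5})$. By the Cauchy--Schwarz inequality and the upper bound for the second moment, the polynomials detected by $\phi_*$ contribute $o(T^\nu)$. Applying Theorem~\ref{th:fields} to the other weights, and then \eqref{MT}, we obtain
\[
\sum_{f\in V(\Z)^\mx}\Psi(f/T)L_f=\frac{T^\nu\cM_T(A_1^\mx)}{\zeta(\frac12)}+o(T^\nu)\sim NT^\nu\log T\int\Psi\cdot\prod_p\E\,g_p(\half,f).
\]
We may choose $\Psi$ equal to $1$ on $\Omega_0$ outside a finite union of boxes of arbitrarily small total volume. By Proposition~\ref{p:upper} with $a=1$ and $b=0$, the formula then also holds with $\Psi$ replaced by the indicator function of $\Omega_0$. Finally, $N\log T=\frac12\log x$ and
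\[
\zeta(2)\prod_p\E\,g_p(\half,f)=\prod_p\frac p{p+1}\int_{V(\Z_p)^\mx}L_p(\half,f)\,df.
\]
Now \eqref{mean} follows from \eqref{orbits} and \eqref{count}. $\Box$

\end{document}
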